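\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dv}{div}

\title{Most monic odd-degree hyperelliptic curves have only one point over $\Q(\mu_{2^\infty})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

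\begin{document}
\maketitle

\begin{abstract}
Parshin and Zarhin have conjectured that a curve of genus at least $2$ has finitely many points over the cyclotomic $\Z_p$-extension of a number field. We prove this for the cyclotomic $\Z_2$-extension of $\Q$ and for a proportion of monic odd-degree hyperelliptic curves of genus $g$ that tends to $1$ as $g\to\infty$. In fact, for these curves the point at infinity is the only point over $K(\mu_{2^\infty})$, for every number field $K$ of odd degree at most $g/25$.
\end{abstract}

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g\geq 2$ over a number field $K$, and let $K_\infty$ be the cyclotomic $\Z_p$-extension of $K$. By Faltings' theorem \cite{Fal83}, $C$ has finitely many points over each layer of $K_\infty$. Parshin and Zarhin conjectured that $C(K_\infty)$ is itself finite (\cite[p.~91]{ZP89}; see also \cite{SV23}). This would follow from Mazur's conjecture \cite{Maz72} that Mordell--Weil groups over $K_\infty$ are finitely generated, but both conjectures are open. Faltings' proof does not carry over: Siksek and Visser \cite{SV23} have shown that the finiteness theorems of Siegel and Shafarevich can fail over $K_\infty$.

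In this paper, we ask whether the conjecture holds for a typical curve. We work with the family of monic odd-degree hyperelliptic curves
\[
\FF_g=\{C\colon y^2=f(x)=x^{2g+1}+c_2x^{2g-1}+\dots+c_{2g+1}\mid c_i\in\Z,\ \disc f\neq0\},
\]
normalized as in \cite{BG13} and ordered by the height $\max|c_i|^{1/i}$. Each $C\in\FF_g$ has a single point at infinity $P_\infty$. Poonen and Stoll \cite{PS14} proved that the proportion of monic odd-degree curves with $C(\Q)=\{P_\infty\}$ tends to $1$ with $g$. We show that this remains true when $\Q$ is replaced by the infinite extension $L=\Q(\mu_{2^\infty})$.

\subsection{Results}

Our theorem also covers points of low degree over $L$, some of which exist for a trivial reason: one can choose $x$ and extract a square root of $f(x)$. Accordingly, we call $P\in C(\overline\Q)$ \emph{expected} if $P=P_\infty$ or $[L(P):L(x(P))]=2$.

\begin{theorem}\label{thm-main}
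The set of curves $C\in\FF_g$ on which every point of degree at most $g/25$ over $\Q(\mu_{2^\infty})$ is expected has lower density at least
\[
1-O\bigl(2^{-g^{1/4}/25}\bigr),
\]
with an absolute implied constant. Each such curve satisfies $C(K(\mu_{2^\infty}))=\{P_\infty\}$ for every number field $K$ of odd degree at most $g/25$.
\end{theorem}

The second assertion follows from the first, as expected points other than $P_\infty$ have even degree. Thus, for $p=2$ and any fixed number field of odd degree, the Parshin--Zarhin conjecture holds for a proportion of $\FF_g$ tending to $1$. We do not obtain density $1$ in a fixed genus, and we neither prove nor use Mazur's conjecture for the Jacobians of these curves.

\subsection{Methods}

We carry out Selmer group Chabauty in all layers of the tower at once. This method originates with McCallum \cite{McC94}. It was developed by Poonen and Stoll \cite{PS14} and Stoll \cite{Sto17}, and was formulated for subvarieties of abelian varieties by Laga and Swaminathan \cite{LS24}. Let $J$ be the Jacobian of $C$, and let $W_d\subset J$ be the image of $\operatorname{Sym}^dC$ under $E\mapsto[E-dP_\infty]$. There are three steps:
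\begin{enumerate}
\item A point of $W_d$ that is new in the $n$th layer yields a rational point on a twist $J_n$ of a power of $J$. As in the work of Mazur and Rubin \cite{MR07}, each $J_n$ has a descent map to the fixed group $\HH^1(\Q,J[2])$. This gives a criterion involving one Selmer group and one subset $\Sigma\subset\HH^1(\Q_2,J[2])$; see \S\S\ref{sec-tower}--\ref{sec-crit}.
\item Although infinitely many layers contribute to $\Sigma$, we show that $\#\Sigma\leq2^{0.85g}$ for most curves; see Proposition~\ref{prop-local}. This is the main part of the proof. Up to a small ambiguity, the descent class of a point is determined by its abelian integrals modulo a uniformizer, and depends on $n$ only through a power of Frobenius. For a divisor of low degree, these integrals satisfy a short linear recurrence.
\item We show that the Selmer group rarely meets $\Sigma$; see \S\ref{sec-proof}. Its elements need not correspond to orbits of the representation used by Bhargava and Gross \cite{BG13}, so we apply their count to a dual Selmer group and transfer the result by Poitou--Tate duality.
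\end{enumerate}

\subsection{Previous work}

The known approach to the Parshin--Zarhin conjecture is to bound a Mordell--Weil rank in the tower. By theorems of Kato \cite{Kat04}, Rohrlich \cite{Roh84} and Ribet \cite{Rib81}, this succeeds for $K=\Q$ when $C$ maps onto an elliptic curve over $\Q$, and more generally when $J$ has a quotient of $\mathrm{GL}_2$-type. For $g\geq2$, such curves have density $0$ in $\FF_g$ \cite{Zar00}. By results of Mazur and Imai, it also succeeds when $J$ has good ordinary reduction at $p$ and its Selmer group over $K_\infty$ is cotorsion; see Ray \cite{Ray21} for explicit versions. Lei and Ponsinet \cite{LP20} give conditional rank bounds in the supersingular case. Theorem~\ref{thm-main} requires no Iwasawa-theoretic hypothesis, and most of the curves it covers have bad reduction at $2$. To our knowledge, for large $g$ the conjecture was not previously known for a positive proportion of $\FF_g$ at any prime.

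Over $\Q$ itself, Laga and Swaminathan \cite{LS24} proved that for each $g\geq4$ a positive proportion of monic odd-degree curves have only the obvious quadratic points. Bhargava, Shankar and Wang \cite{BSW26} have recently bounded average $2$-Selmer sizes over arbitrary number fields. Their curves vary over one fixed field, whereas ours are defined over $\Q$ and must be controlled over infinitely many fields simultaneously.

\section{Selmer group Chabauty in the cyclotomic tower}\label{sec-tower}

In this section, we attach a descent map to each layer of the tower and prove a criterion, Proposition~\ref{prop-chab}, that applies to any subvariety of $J$.

Put $\pi_0=0$ and $\pi_n=\sqrt{2+\pi_{n-1}}$. The fields $L_n=\Q(\pi_n)$ are the layers of the cyclotomic $\Z_2$-extension $L_\infty$ of $\Q$, and $L=L_\infty(i)$. They are totally real, totally ramified at $2$, and unramified at odd primes.

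Let $C\in\FF_g$ and $n\geq1$. Put $e=2^{n-1}$ and fix a generator $\gamma$ of $\operatorname{Gal}(L_n/\Q)$. Let $C_n/L_{n-1}$ be the quadratic twist $Y^2=\pi_n^2f(x)$, which we identify with $C$ over $L_n$ by $Y=\pi_ny$. Let $J_n/\Q$ be the Weil restriction of its Jacobian (cf.\ \cite{MRS07}). For a field $k\supset\Q$, we have
\[
J_n(k)=\{D\in J(L_n\otimes k)\mid\gamma^eD=-D\}.
\]
The cyclotomic ring $\Z[\gamma]/(\gamma^e+1)$ acts on $J_n$. In this ring $\varpi=1-\gamma$ is a prime with residue field $\F_2$, and $\varpi^e/2$ is a unit. The kernel of $\varpi$ on $J_n$ is $J[2]$, so we have injective descent maps
\[
\delta_n\colon J_n(k)/\varpi J_n(k)\hookrightarrow\HH^1(k,J[2]).
\]
Since $2/\varpi=1+\gamma+\dots+\gamma^{e-1}$ induces the trace $J_n[2]\to J[2]$, Shapiro's lemma shows that
\begin{equation}\label{eq-cores}
\delta_n=(\text{corestriction from $L_{n-1}\otimes k$ to $k$})\circ(\text{$2$-descent map of $C_n$}).
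\end{equation}
For $n=0$ we put $C_0=C$, $J_0=J$, $e=1$ and $\varpi=2$, and we let $\delta_0$ be the usual $2$-descent map. Classes in the image of $\delta_0$ are called \emph{soluble}. These definitions apply equally to curves over $\Q_2$.

Let $\Sel^{\mathrm{rel}}J\subset\HH^1(\Q,J[2])$ be the group of classes that are soluble at $\infty$ and at all odd primes $p$ with $p^2\nmid\disc f$.

\begin{lemma}\label{lem-sel}
For every $n\geq0$, we have $\delta_n(J_n(\Q))\subset\Sel^{\mathrm{rel}}J$.
\end{lemma}
\begin{proof}
The condition at $\infty$ follows from \eqref{eq-cores}, since $\pi_n^2$ is totally positive. If $p$ is odd and $p^2\nmid\disc f$, then the Weierstrass model of $C$ over $\Z_p$ is regular with geometrically integral special fiber. The N\'eron model of $J$ therefore has connected special fiber, and $J(\Q_p^{\mathrm{nr}})$ is $2$-divisible. As $J_n\simeq J^e$ over $\Q_p^{\mathrm{nr}}$, the group $\delta_n(J_n(\Q_p))$ consists of unramified classes. For $n=0$ it contains all of them, because both groups have order $\#J(\Q_p)[2]$.
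\end{proof}

For a subvariety $X\subset J$, we define the following analogue of the sets used in \cite{Sto17}:
\[
\Sigma(X)=\bigcup_{n\geq0}\bigl\{\delta_n(D')\bigm| D'\in J_n(\Q_2),\ \varpi^kD'\in X\smallsetminus\{0\}\text{ for some }k\geq0\bigr\}\subset\HH^1(\Q_2,J[2]).
\]

\begin{proposition}\label{prop-chab}
Suppose that no nonzero element of $\Sel^{\mathrm{rel}}J$ localizes into $\Sigma(X)$. Then for every $n\geq0$, every point of $X\cap J_n(\Q)$ has finite odd order.
\end{proposition}
\begin{proof}
We argue as in \cite[Proposition~6.2]{PS14} and \cite[Proposition~2]{LS24}. The group $J_n(\Q)$ is finitely generated, so $\bigcap_k\varpi^kJ_n(\Q)$ is its odd torsion subgroup. Any other $D\in X\cap J_n(\Q)$ has the form $\varpi^kD'$ with $D'\notin\varpi J_n(\Q)$. Then $\delta_n(D')$ is a nonzero element of $\Sel^{\mathrm{rel}}J$ that localizes into $\Sigma(X)$.
\end{proof}

\section{A criterion for all points of low degree to be expected}\label{sec-crit}

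We now take $X$ to be one of the varieties $W_d$. Recall that each point of $J$ is uniquely of the form $[E-\deg(E)P_\infty]$, where $E$ is \emph{reduced}: it is effective of degree at most $g$, and contains neither $P_\infty$ nor a fiber of $x$. The point lies in $W_d$ exactly when $\deg E\leq d$. Write $C^-\in\FF_g$ for the twist $y^2=-f(-x)$ of $C$ by $-1$.

\begin{corollary}\label{cor-crit}
Let $m\leq g/4$. Suppose that both $C$ and $C^-$ have the following properties:
\begin{itemize}
\item no nonzero element of $\Sel^{\mathrm{rel}}J$ localizes into $\Sigma(W_{4m})$; and
\item for all $n\geq0$, no nonzero point of $W_{4m}\cap J_n(\Q_2)$ has finite odd order.
\end{itemize}
Then every point of $C$ of degree at most $m$ over $L$ is expected.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop-chab}, $W_{4m}\cap J_n(\Q)=\{0\}$ for all $n$. If $n\geq1$ and $D\in W_{2m}(L_n)$, then $D-\gamma^eD$ lies in this intersection, so $D$ is defined over $L_{n-1}$. By induction and the case $n=0$, we get $W_{2m}(L_\infty)=\{0\}$. The same holds for $C^-$.

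Now let $D\in W_m(L)$. The sum of $D$ and its complex conjugate lies in $W_{2m}(L_\infty)$, so it vanishes. Hence $D$ comes from an $L_\infty$-point on the variety $W_m$ of $C^-$, and $D=0$. Finally, if $P$ is not expected, its conjugates over $L$ have distinct $x$-coordinates, so their sum is a nonzero reduced divisor. Its degree must therefore exceed $m$.
\end{proof}

\section{Controlling $\Sigma(W_d)$ uniformly in the tower}\label{sec-local}

In this section, we bound $\Sigma(W_d)$ for all $f$ outside a set of small $2$-adic measure. Let $\FF_g(\Z_p)$ be defined like $\FF_g$, with coefficients in $\Z_p$ and the Haar probability measure. A bar denotes reduction. We identify the closed points $z$ of $\mathbb{A}^1_{\F_2}$ with irreducible polynomials, and fix monic lifts $\tilde z\in\Z_2[x]$. Note that $\bar f'$ is a square of degree $2g$.

\begin{definition}
For $f\in\FF_g(\Z_2)$, let $Z$ be the set of $z$ such that $z^2\mid\bar f$, or $z^4\mid\bar f'$, or $f$ is a square modulo $(2,\tilde z)^2$. The last condition says that the $\Z_2$-scheme $y^2=f(x)$ is not regular above $z$. Every $z\in Z$ divides $\bar f'$. Put
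\[
u=\prod_{z\in Z}z^{\ord_z\bar f'},\qquad\mu=\deg u,\qquad\nu=\ord_2\disc f,\qquad t=g^{1/4}/5,
\]
and let $r$ be the number of irreducible factors of $f$ over $\Q_2$. We say that $f$ is \emph{good} if $\mu\leq t$, $r\leq t$ and $\nu\leq t^2$.
\end{definition}

\begin{lemma}\label{lem-good}
The good polynomials form a compact open subset of $\FF_g(\Z_2)$ of measure $1-O(2^{-t/5})$.
\end{lemma}
\begin{proof}
The functions $\mu,\nu,r$ are locally constant and the set $\{\nu\leq t^2\}$ is compact. They are also invariant under translation of $x$, so, as $2g+1$ is odd, we may compute measures among all monic polynomials of degree $2g+1$.

Write $|z|=2^{\deg z}$. The condition $z^{2j}\mid\bar f'$ has probability $|z|^{-j}$. The first and third conditions defining $Z$ each have probability $|z|^{-2}$, and one of them holds if $\ord_zu=2$. Since $\deg u\leq2g$, the Chinese remainder theorem bounds the probability of any given value of $u$ by the corresponding product. The mean of $2^{\mu/5}$ is thus at most
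\[
\prod_z\Bigl(1+2|z|^{-8/5}+\sum_{j\geq2}|z|^{-3j/5}\Bigr)<\infty,
\]
and $\mu>t$ has probability $O(2^{-t/5})$.

Suppose that $\mu\leq t$, and replace $f$ by $f+c$ with $c\in4\Z_2$, which does not change $u$. Up to a unit, $\disc(f+c)=\prod_{f'(\xi)=0}(f(\xi)+c)$, and at most $\mu$ factors are nonunits. If $\nu>t^2$, one of them has valuation greater than $t$. This has probability at most $4t2^{-t}$.

Finally, the map $(f_1,f_2)\mapsto f_1f_2$ on monic polynomials of given degrees has Jacobian determinant $\pm\operatorname{Resultant}(f_1,f_2)$. Hence, over any $\Z_p$ and for any measurable set $\mathcal{E}$,
\begin{equation}\label{eq-divisors}
\int_{\mathcal{E}}\#\{\text{monic divisors of }f\}\,df=\sum_{k=0}^{2g+1}\int_{\deg f_1=k,\ f_1f_2\in\mathcal{E}}|\operatorname{Resultant}(f_1,f_2)|_p\,df_1\,df_2.
\end{equation}
So the mean of $2^r$ is at most $2g+2$, and $r>t$ has probability at most $(2g+2)2^{-t}$.
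\end{proof}

By Krasner's lemma, the groups $\HH^1(\Q_2,J[2])$ for nearby $f$ are canonically identified. The rest of the section is devoted to the following result.

\begin{proposition}\label{prop-local}
Let $g$ be sufficiently large, let $d\leq4g/25$, and let $f$ be good. Then:
\begin{enumerate}
\item[$(a)$] For all $n\geq0$, no nonzero point of $W_d\cap J_n(\Q_2)$ has finite odd order.
\item[$(b)$] $\Sigma(W_d)$ is contained in a set $\Sigma_f$ that is locally constant in $f$ and satisfies $\#\Sigma_f\leq2^{0.85g}$.
\end{enumerate}
\end{proposition}

Fix such $g,d,f$. Let $U=\prod_{z\in Z}\tilde z^{\ord_zu}$, and put
\[
\beta=6\mu(\nu+3),\qquad q=U^{2\beta+2}.
\]
For large $g$ we have $\deg q\leq13t^4<g/48$, and hence
\begin{equation}\label{eq-room}
\deg q+2\mu+4d\leq g.
\end{equation}
Let $\Omega$ be the module of polynomials over $\Z_2$ of degree less than $g$, and let $\Omega_q\subset\Omega$ consist of the multiples of $q$. None of these objects depends on $n$.

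Now fix $n$. If $n\geq1$, put $K=L_{n-1}\otimes\Q_2$, $\pi=\pi_n$ and $\lambda=\pi^2$. If $n=0$, put $K=\Q_2$, $\pi=1$ and $\lambda=2$. In both cases $K/\Q_2$ is totally ramified of degree $e$, with uniformizer $\lambda$; we write $\OO$ for its ring of integers. Let $N=J_n(\Q_2)$, the group of $K$-points of the Jacobian of $C_n$. For $D\in N$ and $w\in\Omega$, define
\[
\ell_D(w)=\frac1\pi\int_D\frac{w\,dx}{2y}\in K,
\]
where the integral is the abelian logarithm. It is additive in $D$, vanishes on torsion, and satisfies
\begin{equation}\label{eq-shift}
|\ell_{\varpi D}(w)|=|\lambda|\,|\ell_D(w)|.
\end{equation}
This is clear for $n=0$. For $n\geq1$, the integral is Galois equivariant with values in $\pi K$. The operator $1-\gamma$ strictly decreases absolute values on $\pi K^\times$, so it multiplies them by at most $|\lambda|$. Its $e$th power multiplies them by exactly $|2|=|\lambda|^e$, which forces equality at each step.

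\subsection{Extending the integrals}

A divisor \emph{lies over} a set of closed points of $\PP^1_{\F_2}$ if the $x$-coordinates of its points reduce into that set. Given a finite set $S$ of closed points of $\mathbb{A}^1_{\F_2}$ and $j\in\Z$, let
\[
H_j=\{A/B\mid A,B\in\Z_2[x],\ B\text{ monic},\ \bar B\text{ has no zero in }S,\ \deg A-\deg B\leq j\}.
\]
Then $\bar H_j=H_j/2H_j$ consists of the elements of $\F_2(x)$ that are regular on $S$ and have degree at most $j$. The operator
\[
\partial F=f'F+2fF'
\]
maps $H_{-g-1}$ to $H_{g-1}$, and $d(yF)=\partial F\,dx/2y$.

Let $E=\sum n_PP$ be a $K$-rational divisor on $C_n$ lying over $S\cup\{\infty\}$. For $F\in\OO\otimes H_{-g-1}$, the function $yF$ is bounded by $1$ at all points over $S\cup\{\infty\}$, and vanishes at $P_\infty$. An integral element of $\pi K$ lies in $\pi\OO$, so
\begin{equation}\label{eq-pairing}
\langle E,F\rangle:=\frac1\pi\sum_Pn_P\,(yF)(P)\in\OO.
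\end{equation}
The next lemma is a residue calculation in the spirit of Coleman's reciprocity law \cite{Col89}.

\begin{lemma}\label{lem-extend}
Let $D=[E-\deg(E)P_\infty]$. Then $\ell_D$ extends to a $\Z_2$-linear map $\ell\colon H_{g-1}\to K$ with bounded image such that $\ell(\partial F)=\langle E,F\rangle$ for all $F\in H_{-g-1}$.
\end{lemma}
\begin{proof}
It suffices to construct $\ell$ with values in a finite extension $K'$ of $K(\pi)$, and then compose with a $K$-linear retraction $K'\to K$. Choose $K'$ and affine points $Q_1,\dots,Q_g\in C(K')$ lying over $\infty$, with distinct $x$-coordinates. The Abel--Jacobi map is a local isomorphism at $(Q_1,\dots,Q_g)$, and $J(K')$ is profinite. So there are an integer $m\geq1$, points $Q_i'$ arbitrarily close to $Q_i$, and a function $h$ with
\[
\dv h=m(E-\deg(E)P_\infty)-\sum_i(Q_i'-Q_i).
\]
For $\eta=w\,dx/2y$ with $w\in H_{g-1}$, define $I(\eta)=\sum_i\int_{Q_i}^{Q_i'}\eta$ by integrating power series. These forms are analytic and uniformly bounded on fixed discs around the $Q_i$, so $I$ is bounded.

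Since $\bar f$ has odd degree, the Gauss norm on $K'(x)$ extends to a multiplicative norm $\|A+By\|=\max(\|A\|,\|B\|)$ on $K'(C)$. Let $\iota$ be the hyperelliptic involution and put $\psi=h/\iota^*h$. Then $\|\psi-1\|\leq|2|$, so the functions $l_k=-\sum_{j=1}^k(1-\psi)^j/j$ form a Cauchy sequence. Write $\Res$ for the sum of the residues at all points over $S\cup\{\infty\}$. Taking the trace to $\PP^1$ and expanding at the boundary of each residue disc gives $|\Res(v\,dx)|\leq\|v\|$ for all $v\in K'(C)$. Hence $R(\eta)=\lim_k\Res(l_k\eta)$ exists and is bounded.

If $\eta$ is holomorphic, then $R(\eta)=0$ by the residue theorem, while $I(\eta)=m\int_D\eta$. If $\eta=d(yF)$, we integrate by parts, using $dl_k=(1-(1-\psi)^k)\,d\psi/\psi$. This gives
\[
R(\eta)=-\Res(yF\,d\psi/\psi)=-2(yF)(\dv h)=-2\bigl(m\pi\langle E,F\rangle-I(\eta)\bigr).
\]
Thus $\ell(w)=(I(\eta)-R(\eta)/2)/(m\pi)$ has the required properties.
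\end{proof}

\subsection{Local class groups and integrality}

Let $\mathcal{C}$ be the double cover of $\PP^1_\OO$ given by $Y^2=\pi^2f(x)$. It is a normal model of $C_n$, and its special fiber is homeomorphic to $\PP^1_{\F_2}$. For a closed point $z$, let $\Lambda_z\subset B_z$ be the local rings of $\PP^1_\OO$ and $\mathcal{C}$ there. If $z$ is $\infty$ or a simple zero of $\bar f$, let $T_z$ be the sum of the Weierstrass points over $z$. We identify divisors on $C_n$ with their closures in $\mathcal{C}$.

\begin{lemma}\label{lem-class}
\begin{enumerate}
\item[$(a)$] Let $z\neq\infty$ and let $E$ be a Weil divisor on $\operatorname{Spec}B_z$. There is a function $h$ such that $\dv h-E$ is effective and pushes forward to the divisor of some $c\in\Lambda_z$, where $\ord_z\bar c\leq\ord_z\bar f$ if $n\geq1$, and $\ord_z\bar c\leq\ord_z\bar f'$ if $n=0$.
\item[$(b)$] Let $z\notin Z$. If $n\geq1$ and $z$ is $\infty$ or a zero of $\bar f$, then $\Cl(B_z)$ is generated by $T_z$. Otherwise it is trivial.
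\item[$(c)$] We have $\prod_{z\in Z}\#\Cl(B_z)\leq2^{\beta e}$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ The fractional ideal $I=\{h\mid\dv h\geq E\}$ is reflexive, so it is free of rank $2$ over the regular ring $\Lambda_z$. In a basis $h_1,h_2$, multiplication by $Y$ has a matrix
\[
M=\begin{pmatrix}b&-c^*\\c&-b\end{pmatrix},\qquad b^2-cc^*=\pi^2f.
\]
As $I/B_zh_1\simeq\Lambda_z/(c)$, the divisor $\dv h_1-E$ pushes forward to $\dv c$. The same holds for $h_2$ and $c^*$. Suppose that $z^m$ divides both $\bar c$ and $\bar c^*$. If $n=0$, differentiating shows that $z^m\mid\bar f'$. If $n\geq1$, then $z^m\mid\bar b$, so $\lambda f\in(\lambda,\tilde z^m)^2$ and $z^m\mid\bar f$. Hence $h_1$ or $h_2$ will do; say $h_1$ does.

$(b)$ For $n=0$ the ring $B_z$ is regular, so let $n\geq1$. If $c$ is a unit, then $E$ is principal; this settles the case of finite $z$ with $z\nmid\bar f$. Suppose that $\ord_z\bar f=\ord_z\bar c=1$. Then $b$ lies in the maximal ideal $(\lambda,c)$, and after adding a multiple of $h_1$ to $h_2$ we have $b=\lambda b_1$. Now $cc^*=\lambda(\lambda b_1^2-f)$ shows that $c^*/\lambda$ is a unit. So $\dv h_2-E$ is the reduced special fiber, which equals $\dv Y-T_z$. The same argument applies in the chart at infinity.

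$(c)$ We use a rigidity argument like Maranda's \cite{Mar53}. For $z\in Z$, part $(a)$ gives $\ord_z\bar c\leq2\ord_zu$. By Hensel's lemma and a change of $h_2$, we may take $c\in\OO[x]$ monic of degree at most $m_z=2\deg z\cdot\ord_zu$, and $b\in\OO[x]$ of smaller degree. There are at most $2^{3m_z(\nu+3)e}$ such pairs modulo $2^{\nu+3}$, and $\sum_zm_z=2\mu$. So it suffices to show that congruent pairs give conjugate matrices $M_1,M_2$.

Since $\bar c\neq0$, the entries $c^*$ are congruent as well. Thus $M_2-M_1=2^{\nu+3}X$ with $X$ integral, and $M_1^2=M_2^2$ gives $M_2X+XM_1=0$. The operator $P\mapsto M_2P-PM_1$ therefore sends $M_2X$ to $2\pi^2fX$ and $M_2'X$ to $\pi^2f'X$. Write $2^\nu=s_1f+s_2f'$ with $s_i\in\Z_2[x]$. Then
\[
P=1-4\pi^{-2}(s_1M_2+2s_2M_2')X
\]
is invertible and satisfies $M_2P=PM_1$.
\end{proof}

A divisor on $\mathcal{C}$ that is principal at each of finitely many closed points can be moved off all of them, since line bundles over a semilocal ring are trivial. Once it avoids one closed point, it has no vertical part. Lemma~\ref{lem-class}$(b)$ thus shows that for every $D\in N$ we can write
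\begin{equation}\label{eq-move}
D+T=[E-\deg(E)P_\infty],\qquad T\in J(\Q_2)[2],
\end{equation}
where $E$ lies over a finite set $S\supset Z$ that contains neither $\infty$ nor any zero of $\bar f\bar f'$ outside $Z$. Let $N_0\subset N$ be the image of the kernel of $\Cl(\mathcal{C})\to\prod_{z\in Z}\Cl(B_z)$. It has index at most $2^{\beta e}$. For $D\in N_0$ we may instead take $S$ to contain no zero of $\bar f'$ at all.

We now reduce differentials modulo exact ones, much as in Kedlaya's algorithm \cite{Ked01}.

\begin{lemma}\label{lem-integral}
If $D\in N_0$, then $\ell_D(\Omega)\subset\OO$. For every $D\in N$, we have $\ell_D(\Omega_q)\subset\OO$. More precisely, let $E$ and $S$ be as in \eqref{eq-move} and let $w\in\Omega_q$. Then $\ell_D(w)\equiv\langle E,F\rangle\pmod 2$ for some $F\in H_{-g-1}$ with $\bar F=\bar w/\bar f'$.
\end{lemma}
\begin{proof}
Let $\ell$ be the extension of $\ell_D=\ell_{D+T}$ given by Lemma~\ref{lem-extend}. Modulo $2$, the operator $\partial$ is multiplication by $\bar f'$. If $D\in N_0$ and $S$ contains no zero of $\bar f'$, then $H_{g-1}=\partial H_{-g-1}+2H_{g-1}$. Since $\ell$ is bounded, \eqref{eq-pairing} gives $\ell(H_{g-1})\subset\OO$.

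It follows that the image of $N$ in $\Hom(\Omega,\pi K/\pi\OO)$ under integration is a $2$-group of order at most $2^{\beta e}$. It is stable under $\varpi$, hence killed by $\varpi^{\beta e}$, and so by $2^\beta$. Thus $\ell_D(\Omega)\subset2^{-\beta}\OO$ for all $D\in N$. For $S$ as in \eqref{eq-move}, the part of $\bar f'$ supported on $S$ is $u$. As $\mu\leq g$, we have $H_{g-1}=\Omega+\partial H_{-g-1}+2H_{g-1}$, and therefore $\ell(H_{g-1})\subset2^{-\beta}\OO$.

Say that an element of $H_i$ is divisible by $U^j$ if it lies in $U^jH_{i-j\mu}$. If $w\in H_{g-1}$ is divisible by $U^j$ with $j\geq2$, then $\bar w/\bar f'$ has a lift $F\in H_{-g-1}$ divisible by $U^{j-1}$. We get $w=\partial F+2w_1$, where $w_1\in H_{g-1}$ is divisible by $U^{j-2}$. For $w\in\Omega_q$ we can do this $\beta+1$ times, obtaining
\[
w\in\partial(F+2H_{-g-1})+2^{\beta+1}H_{g-1}.
\]
Applying $\ell$ finishes the proof.
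\end{proof}

We may now define $\phi_D\in\Hom(\Omega_q,\F_2)$ to be the reduction of $\ell_D$ modulo $\lambda$. The group in which $\phi_D$ lies is independent of $n$.

\subsection{Divisors of low degree}

For nonzero $b\in\F_2[x]$ of degree at most $d$, let $V_b\subset\Omega_q/2\Omega_q$ be the space of multiples of $\bar qu^2b^3$ of degree less than $g-d$. Its codimension is at most $2\mu+4d$. Let $\Phi\subset\Hom(\Omega_q,\F_2)$ be the set of functionals that vanish on some $V_b$. Then
\begin{equation}\label{eq-Phi}
\#\Phi\leq2^{5d+2\mu+1}.
\end{equation}

\begin{lemma}\label{lem-low}
Let $D\in W_d\cap N$ be nonzero. Then $D$ does not have finite odd order, and $\phi_{D'}\in\Phi$ whenever $D=\varpi^kD'$ with $D'\in N$.
\end{lemma}
\begin{proof}
Let $E$ be the reduced divisor of $D$, which is $K$-rational on $C_n$. Let $a\in\OO[x]$ be a polynomial of degree at most $d$ that vanishes on $E$ and has $\bar a\neq0$. Let $S$ be the set of zeros of $\bar au$. Take $\ell$ as in Lemma~\ref{lem-extend}, extended $\OO$-linearly.

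Let $j\in\{0,2\beta+2\}$ and $m=g-1-j\mu$, and let $\mathfrak{a}\subset K$ be the bounded $\OO$-module generated by $\ell(U^jH_m)$. Let $V\subset\bar H_{m-d}$ consist of the functions divisible by $u^2\bar a^3$ at every point of $S$. We claim that
\begin{equation}\label{eq-recurrence}
\ell(U^jw)\in\lambda\mathfrak{a}\qquad\text{for all $w\in H_m$ with $\bar w\in V$.}
\end{equation}
Since $\ord_z\bar f'\leq2$ for $z\notin Z$, the part of $\bar f'$ supported on $S$ divides $u\bar a^2$. So $\bar w/(\bar f'\bar au)$ lifts to some $F_1\in H_{m-d-2g-\mu}$. The function $F=aU^{j+1}F_1$ lies in $\OO\otimes H_{-g-1}$ and vanishes on $E$, so $\ell(\partial F)=0$. But $U^{-j}\partial F$ lies in $\OO\otimes H_m$ and reduces to $\bar w$. This proves \eqref{eq-recurrence}.

By \eqref{eq-room}, every element of $\bar H_m$ is congruent modulo $V$ to a polynomial of degree at most $m$. By \eqref{eq-recurrence} and Nakayama's lemma, $\mathfrak{a}$ is therefore generated by the values of $\ell_D$ on the multiples of $U^j$ in $\Omega$.

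Take $j=0$. If $D$ is torsion, then $\mathfrak{a}=0$, so $\langle E,F\rangle=0$ for all $F\in H_{-g-1}$. Apply this to $F=x^i/B$ for $0\leq i<d$, with a fixed allowable denominator $B$ of large degree. The distinct points of $E$ have distinct $x$-coordinates, so the Vandermonde determinant shows that $y$ vanishes at each of them. Hence $D$ has order $2$.

Take $j=2\beta+2$. If $D=\varpi^kD'$, then $\mathfrak{a}\subset\lambda^k\OO$ by \eqref{eq-shift} and Lemma~\ref{lem-integral}. Now \eqref{eq-recurrence} and \eqref{eq-shift} show that $\phi_{D'}$ vanishes on $V_{\bar a}$.
\end{proof}

\subsection{Recovering the descent class}

It remains to show that $\phi_D$ nearly determines $\delta_n(D)$. Write $f=f_1f_2$ with $f_i\in\Z_2[x]$ monic, where $\bar f_1$ is the product of the simple factors of $\bar f$. Then $\deg f_2\leq2\mu$. Put $R_i=\Q_2[x]/(f_i)$. The algebra $R_1$ is unramified, with ring of integers $\OO_1=\Z_2[\theta]$, where $\theta$ is the class of $x$. By \cite{Sch95}, there is a natural embedding
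\[
\HH^1(\Q_2,J[2])\hookrightarrow R_1^\times/R_1^{\times2}\times R_2^\times/R_2^{\times2},
\]
and similarly over $K$; corestriction corresponds to the norm. Let $\Theta\subset R_1^\times/R_1^{\times2}$ be the subgroup generated by the image of $\delta_0(J(\Q_2)[2])$, the elements $-1$ and $2$ of each field factor, the group $1+4\OO_1$, and the elements $\tilde z(\theta)$ for $z\in Z$. Then
\begin{equation}\label{eq-Theta}
\#\Theta\leq2^{4r+\mu},\qquad\#R_2^\times/R_2^{\times2}\leq2^{2r+2\mu}.
\end{equation}

For $\phi\in\Hom(\Omega_q,\F_2)$, let $\mathcal{P}(\phi)\subset\OO_1/2\OO_1$ be the set of values $\rho(\bar\theta)$, as $\rho,G\in\F_2(x)$ range over all pairs such that:
\begin{enumerate}
\item[(i)] $\rho$ and $G$ are regular at the zeros of $\bar f_1$, and $\rho(\infty)=0$;
\item[(ii)] $\bar q^2(\rho+\bar fG^2)$ is a polynomial; and
\item[(iii)] $\phi(w)=\Res_\infty(G\bar w\,dx)$ for all $w\in\Omega_q$.
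\end{enumerate}

\begin{lemma}\label{lem-descent}
We have $\#\mathcal{P}(\phi)\leq2^{2\deg q}$ for every $\phi$. If $n\geq1$ and $D\in N$, then the $R_1$-component of $\delta_n(D)$ lies in $(1+2b^e)\Theta$ for some $b\in\mathcal{P}(\phi_D)$.
\end{lemma}
\begin{proof}
\emph{The size of $\mathcal{P}(\phi)$.} The conditions are additive, so we may assume $\phi=0$. Then (iii) says that $G=G_0/\bar q+G_1$, with $G_0$ a polynomial and $\deg G_1\leq-g-1$. By (i) and (ii), $s=\bar q^2(\rho+\bar fG_1^2)$ is a polynomial of degree less than $2\deg q$. Since $G_1$ is regular at the zeros of $\bar f_1$, we have $\rho(\bar\theta)=s(\bar\theta)/\bar q(\bar\theta)^2$. The bound follows.

\medskip\noindent\emph{Construction of $\rho$ and $G$.} Take $T$, $E=\sum n_PP$ and $S$ as in \eqref{eq-move}, and put $a=\prod_P(x-x(P))^{n_P}\in K(x)$. For each $z\in S$, Lemma~\ref{lem-class}$(a)$ gives a function $h_z$ of norm $ac_z$, where $c_z\in\Lambda_z$ and $\ord_z\bar c_z\leq\ord_z\bar f$. In particular, $c_z$ is a unit for $z\notin Z$. As $h_z$ is a unit at the generic point of the special fiber, we can write $h_z=A_z(1+YG_z)$, with $A_z,G_z\in K(x)$, $\|A_z\|=1$ and $\|G_z\|\leq1$. Then
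\begin{equation}\label{eq-norm}
ac_z=A_z^2(1-\lambda fG_z^2).
\end{equation}
Hence $\bar a$ has even order at all finite points outside $Z$, and we can write
\[
a=\sigma\alpha^2(1+\lambda\tilde\rho),\qquad\|\tilde\rho\|\leq1.
\]
Here $\sigma$ is a product of distinct $\tilde z$ with $z\in Z$, and $\alpha$ is a product of integer powers of the $\tilde z$ with $z\in S$. The function $1+\lambda\tilde\rho$ is a ratio of monic polynomials of equal degree whose roots reduce into $S$. So the reduction $\rho$ of $\tilde\rho$ has poles only in $S$ and vanishes at $\infty$. Let $G$ be the sum over $z\in S$ of the principal part of $\bar G_z$ at $z$. Condition (i) holds.

By \eqref{eq-norm}, $(\bar A_z/\bar\alpha)^2=\bar\sigma\bar c_z$, so $\bar A_z/\bar\alpha$ lifts to some $s_z\in\Lambda_z$. Because $\lambda\mid2$, we have $s_z^2\equiv(A_z/\alpha)^2\pmod{\lambda^2}$. Using \eqref{eq-norm} again, we find that the element $(\sigma c_z-s_z^2)/\lambda$ of $\Lambda_z$ reduces to $\bar\sigma\bar c_z(\rho+\bar f\bar G_z^2)$. As $\ord_z(\bar\sigma\bar c_z)\leq\ord_z\bar q^2$, this gives (ii).

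For (iii), let $w$ and $F$ be as in Lemma~\ref{lem-integral}. The part of $\dv h_z$ over $z$ is $E_z+E_z'$, where $E_z$ is the part of $E$ over $z$ and $c_z$ vanishes on $E_z'$. Since $\ord_z\bar F\geq\ord_z\bar c_z$, we have $F\in c_z\Lambda_z+\lambda\Lambda_z$. The argument for \eqref{eq-pairing} then gives $\langle E_z',F\rangle\in\lambda\OO$. On the other hand, taking the trace of $yF\,dh_z/h_z$ to $\PP^1$ gives
\[
\langle E_z+E_z',F\rangle=\sum_{x_0\text{ over }z}\Res_{x_0}\frac{F\,\partial G_z\,dx}{1-\lambda fG_z^2}\equiv\Res_z(\bar F\bar f'\bar G_z\,dx)=\Res_z(G\bar w\,dx)\pmod\lambda,
\]
where $\Res_z$ is the sum over the geometric points of $z$. Summing over $z$ and applying the residue theorem yields (iii). Thus $\rho(\bar\theta)\in\mathcal{P}(\phi_D)$.

\medskip\noindent\emph{The descent class.} The $R_1$-component of the $2$-descent map of $C_n$ is induced by $P\mapsto\lambda(x(P)-\theta)$. It therefore sends $D+T$ to the class of
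\[
(-\lambda)^{\deg E}\sigma(\theta)\bigl(1+\lambda\tilde\rho(\theta)\bigr).
\]
It sends $T$ to $\delta_0(T)$ times an element equal to $1$ or $\lambda$ in each factor. By \eqref{eq-cores}, we must take norms from $K\otimes R_1$ to $R_1$. The norm of $\lambda$ is $2$, so every term other than $1+\lambda\tilde\rho(\theta)$ contributes an element of $\Theta$.

It remains to show that the norm of $1+\lambda b$ is congruent to $1+2\bar b^e$ modulo $4$, for $b\in\OO\otimes\OO_1$. In the quadratic step from the $j$th layer to the one below, the norm of $1+\pi_jb$ is $1+\operatorname{Tr}(\pi_jb)-\pi_j^2\operatorname{N}(b)$. Here $\pi_j^2$ is a uniformizer of the lower layer, the trace is divisible by $2\pi_j^2$, and $\operatorname{N}(b)$ reduces to $\bar b^2$. So each of the $n-1$ steps squares $\bar b$, as required.
\end{proof}

The bottom layer needs a separate argument.

\begin{lemma}\label{lem-bottom}
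Let $n=0$. The set $\{\delta_0(D)\mid D\in J(\Q_2),\ \phi_D\in\Phi\}$ has at most $2^{\deg q+3r}\#\Phi$ elements and is locally constant in $f$.
\end{lemma}
\begin{proof}
The fibers of $\mathcal{C}$ are geometrically integral, so $\mathcal{J}=\operatorname{Pic}^0_{\mathcal{C}/\Z_2}$ is a smooth separated group scheme \cite[\S9.3]{BLR90}. Its Lie algebra is dual to $\Omega\,dx/2y$. The involution $\iota$ acts as $-1$ on $\mathcal{J}$ and acts trivially on the special fiber of $\mathcal{C}$. So $\mathcal{J}_{\F_2}$ is killed by $2$; it is therefore unipotent and has $2^g$ points.

The kernel of reduction modulo $4$ in $\mathcal{J}(\Z_2)$ thus has index $4^g$, with quotient killed by $4$. The logarithm maps this kernel isomorphically onto $4\Hom(\Omega,\Z_2)$. Since $\mathcal{J}(\Z_2)\subset N_0$, the logarithm maps $\mathcal{J}(\Z_2)$ into $\Hom(\Omega,\Z_2)$. Comparing indices, the cokernel has order $\#\mathcal{J}(\Z_2)_{\mathrm{tors}}\leq\#J(\Q_2)[4]\leq4^r$. Hence $D\mapsto\phi_D$ has an image of order at least $2^{g-\deg q-2r}$. As $\#J(\Q_2)/2J(\Q_2)\leq2^{g+r}$, the bound follows.

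The sets $\Omega_q$ and $\Phi$ are locally constant in $f$. By smoothness of the relative Jacobian, representatives of $J(\Q_2)/2J(\Q_2)$ extend to analytic sections near $f$. Their descent classes are locally constant, and so is the order of $J(\Q_2)/2J(\Q_2)$; hence they remain representatives. Their logarithms vary continuously (cf.\ \cite[\S8]{PS14}), so their functionals $\phi_D$ are locally constant too.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-local}]
Part $(a)$ is contained in Lemma~\ref{lem-low}. For $(b)$, let $\Sigma_f$ be the union of the set in Lemma~\ref{lem-bottom} and the set of classes whose $R_1$-component lies in $(1+2b^{2^i})\Theta$ for some $i\geq0$, $\phi\in\Phi$ and $b\in\mathcal{P}(\phi)$. It contains $\Sigma(W_d)$ by Lemmas~\ref{lem-low} and~\ref{lem-descent}. It is locally constant, because $\Theta$ is and $\mathcal{P}(\phi)$ depends only on $\bar f$, $\bar q$ and $\phi$.

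The Frobenius automorphism of $\OO_1/2\OO_1$ has order at most $(2g+1)^r$, which bounds the number of relevant values of $i$. Together with \eqref{eq-Phi} and \eqref{eq-Theta}, this gives
\[
\log_2\#\Sigma_f\leq5d+2\deg q+O(t\log g)\leq\Bigl(\frac45+\frac1{24}+o(1)\Bigr)g\leq0.85g
\]
for large $g$.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}\label{sec-proof}

We begin by recalling what we need from Bhargava and Gross \cite{BG13}. Let $G$ be the split group $\mathrm{SO}_{2g+1}$, acting on the space $V$ of self-adjoint operators of trace zero. Over a field $k$ of characteristic $0$, the orbits with characteristic polynomial $f$ have stabilizer $J[2]$, and they correspond to the classes in the kernel of $\HH^1(k,J[2])\to\HH^1(k,G)$. We call these classes \emph{split}. A split class over $\Q_p$ is \emph{integral} if its orbit meets $V(\Z_p)$. Soluble classes are split, and they are integral when $p$ is odd and $f\in\FF_g(\Z_p)$; see \cite[\S\S4, 5, 8]{BG13}.

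Write $h_p=\#J(\Q_p)[2]$, and let $\FF_{g,X}$ be the set of irreducible $f\in\FF_g$ of height less than $X$. Reducible polynomials have density $0$.

\begin{theorem}[{Bhargava--Gross \cite[\S\S10--12]{BG13}}]\label{thm-BG}
For each prime $p$, let $\chi_p\geq0$ be a bounded, locally constant function of the pairs $(f,\xi)$ with $f\in\FF_g(\Z_p)$ and $\xi\in\HH^1(\Q_p,J[2])$, supported on integral classes. Suppose that for almost all $p$ it is the indicator function of the soluble classes. Then
\[
\limsup_{X\to\infty}\frac1{\#\FF_{g,X}}\sum_{f\in\FF_{g,X}}\ \sum_{\substack{0\neq\xi\in\HH^1(\Q,J[2])\\ \xi\text{ soluble at }\infty}}\ \prod_p\chi_p(f,\xi_p)\ \leq\ 2^{1-g}\prod_p\int_{\FF_g(\Z_p)}\frac1{h_p}\sum_\xi\chi_p(f,\xi)\,df.
\]
\end{theorem}

In \cite{BG13} this count is applied to soluble classes, but solubility at a finite place is needed there only to produce integral representatives. Indeed, by the Hasse principle for quadratic forms and because $G$ has class number one, the left side counts irreducible $G(\Z)$-orbits on $V(\Z)$ with weight $\prod_p\chi_p/m_p$. Here $m_p$ is the number of $G(\Z_p)$-orbits in a $G(\Q_p)$-orbit, weighted by the indices of their stabilizers. Their count with congruence conditions and their change-of-variables formula give the right side, in which $2$ is the Tamagawa number of $G$ and $2^{-g}$ is the real mass. See also \cite{BSW26} for an axiomatic account.

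\begin{proposition}\label{prop-count}
Let $\mathcal{U}\subset\FF_g(\Z_2)$ be a compact open set on which $J[2]$ and the set of split classes are constant, and let $s\in\HH^1(\Q_2,J[2])$. The set of $C\in\FF_g\cap\mathcal{U}$ for which some nonzero element of $\Sel^{\mathrm{rel}}J$ localizes into $\{0,s\}$ has upper density at most $2^{-g+O(\sqrt g)}\operatorname{vol}(\mathcal{U})$, with an absolute implied constant.
\end{proposition}
\begin{proof}
We may assume that $s\neq0$. Fix a bound $M$, and call an odd prime $p\leq M$ \emph{bad} if $p^2\mid\disc f$. Put $\Pi=\prod_{p\text{ bad}}h_p$ and $Q=2^gh_2$, so that $\#\HH^1(\Q_2,J[2])=Q^2$.

Let $\mathcal{S}$ be the group of global classes that lie in $\{0,s\}$ at $2$, are arbitrary at bad primes, and are soluble elsewhere. The dual Selmer group $\mathcal{S}^*$ consists of the classes that lie in $s^\perp$ at $2$, vanish at bad primes, and are soluble elsewhere. The Greenberg--Wiles formula \cite[Theorem~8.7.9]{NSW08} gives
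\begin{equation}\label{eq-GW}
\#\mathcal{S}=\frac{2\Pi}{Q}\,\#\mathcal{S}^*,
\end{equation}
the local factors being $2^{-g}$ at $\infty$, $2/h_2$ at $2$, $h_p$ at bad primes, and $1$ elsewhere.

A class in $\mathcal{S}^*$ is split at every place other than $2$, so it is split at $2$ by Hilbert reciprocity. The split classes at $2$ are the zeros of a quadratic form whose bilinear form is the Tate pairing. To see this, note that $J[2]\subset G$ is the group of even sign changes in an eigenbasis. Its preimage in the spin group is a central extension by $\mu_2$ whose commutator is the Weil pairing. The connecting map to $\operatorname{Br}(\Q_2)[2]$ is then such a quadratic form \cite[\S2]{PR12}, and it measures the Hasse invariant. Gauss sums of nondegenerate quadratic forms on a space of order $Q^2$ are $\pm Q$, so $s^\perp$ contains at most $Q^2/4+Q/2$ split classes.

By compactness of $\mathcal{U}$, all these classes become integral when $f(x)$ is replaced by $4^{k(2g+1)}f(x/4^k)$ for a fixed large $k$. This substitution preserves the curves and the measures at odd primes, and multiplies all heights by $4^k$. We may therefore apply Theorem~\ref{thm-BG}, taking for $\chi_2$ the indicator function of the split classes in $s^\perp$ over $\mathcal{U}$. At an odd prime $p$, take $\chi_p$ to be $h_p$ times the indicator function of $0$ if $p$ is bad for $f$, and the indicator function of the soluble classes otherwise. Every odd prime contributes a factor $1$. Writing $\operatorname{Avg}$ for the upper average over $\FF_g\cap\mathcal{U}$, with reducible $f$ omitted, we obtain
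\[
\operatorname{Avg}\bigl(\Pi\cdot(\#\mathcal{S}^*-1)\bigr)\leq\frac2Q\Bigl(\frac{Q^2}4+\frac Q2\Bigr)=\frac Q2+1.
\]
By \eqref{eq-GW}, it follows that
\begin{equation}\label{eq-avg}
\operatorname{Avg}(\#\mathcal{S}-1)\leq\frac2Q\bigl(1+\operatorname{Avg}\Pi\bigr).
\end{equation}

Next we bound $\operatorname{Avg}\Pi$, which is a product of local means. The number $h_p$ is at most the number of monic divisors of $f$ over $\Z_p$. Formula \eqref{eq-divisors} also holds on the hyperplane of trace zero, so the mean of $h_p$ is at most $2g+2$. We use this for the $O(\log g)$ primes dividing $2g+1$. For other odd $p$, translation lets us apply \eqref{eq-divisors} to all monic polynomials with $p^2\mid\disc f$. The pairs $(f_1,f_2)$ with nonunit resultant have measure at most $1/p$, so they contribute at most $p^{-2}$. The remaining pairs satisfy $p^2\mid\disc f_1\disc f_2$, which has probability $O(p^{-2})$ uniformly in the degrees (see \cite[(1)]{BSW22}). Hence, independently of $M$,
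\[
\operatorname{Avg}\Pi\leq(2g+2)^{O(\log g)}\prod_p\bigl(1+O(g/p^2)\bigr)=2^{O(\sqrt g)}.
\]
By \eqref{eq-avg}, the curves with $\mathcal{S}\neq0$ have upper density at most $2^{-g+O(\sqrt g)}\operatorname{vol}(\mathcal{U})$.

A class as in the proposition lies in $\mathcal{S}$ unless $p^2\mid\disc f$ for some $p>M$. Among all monic integer polynomials of degree $2g+1$, those with such a prime have upper density tending to $0$ as $M\to\infty$, by Bhargava, Shankar and Wang \cite[Theorem~1.5 and \S4]{BSW22}. The same holds in $\FF_g$, since each $f$ of height less than $X$ has at least $X$ integer translates of height $O_g(X)$, all with the same discriminant. Letting $M\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We may assume that $g$ is large. Let $m=\lfloor g/25\rfloor$ and $d=4m$. Partition the good polynomials into finitely many compact open sets on which $J[2]$, the split classes and $\Sigma_f$ are constant. On each of them, apply Proposition~\ref{prop-count} to every $s\in\Sigma_f$. By Lemma~\ref{lem-good} and Proposition~\ref{prop-local}, the curves that lack one of the two properties in Corollary~\ref{cor-crit} have upper density at most
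\[
O(2^{-t/5})+2^{0.85g}\cdot2^{-g+O(\sqrt g)}=O\bigl(2^{-g^{1/4}/25}\bigr).
\]
The map $C\mapsto C^-$ is a height-preserving involution of $\FF_g$, so requiring the same properties of $C^-$ at most doubles this bound. Corollary~\ref{cor-crit} applies to all the remaining curves.
\end{proof}

\end{document}
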